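\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\conf}{\operatorname{Conf}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bs}{\mathbf{s}}

\begin{document}

\title[Cluster modular groups of higher Teichm\"uller spaces]{Cluster Variables and Cluster Modular Groups of Higher Teichm\"uller Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cluster modular group of the Fock--Goncharov moduli spaces of $G$-local systems on $S$. Here $G$ is any simple group of rank at least two, and $S$ is any closed oriented surface with at least three punctures, other than the thrice-punctured sphere. We prove that this group is generated by the mapping class group, the outer automorphisms of $G$ and the Weyl groups at the punctures, and that the mutation class determines $G$ and $S$. The main step is a structure theorem: up to the Weyl groups, every cluster variable is a cluster variable of a configuration space of flags, evaluated on an ideal polygon. In particular, for $G=\SL_k$ all cluster variables come from Grassmannians.
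\end{abstract}

\maketitle

\section{Introduction}

In this paper $G$ is a simply connected complex simple group of rank $r\geq 2$, with Weyl group $W$. The surface $S$ is the complement of a finite set $P$ of punctures in a connected closed oriented surface. We assume that $|P|\geq 3$ and that $S$ is not the thrice-punctured sphere.

\subsection{Cluster modular groups of moduli spaces of local systems}

Fock and Goncharov \cite{FG2} attach to each mutation class of exchange matrices a pair of varieties $(\mathscr A,\mathscr X)$ and a discrete group of symmetries, the \emph{cluster modular group}.\footnote{Appendix~\ref{app} collects the definitions and the general results that we use.} This group permutes the canonical bases predicted by their duality conjecture. Shen and Weng \cite{SW} established the duality for Grassmannians. They deduced a cyclic sieving phenomenon from a single element of the group, the rotation. It is a basic problem to find all the elements. The difficulty is that they are defined by arbitrary sequences of mutations.

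The motivating example of the theory is the pair $(\mathscr A_{G,S},\mathscr X_{G,S})$ of moduli spaces of local systems, whose positive real points form the higher Teichm\"uller spaces \cite{FG1}. Let $\mathcal G_{G,S}$ be its cluster modular group. Goncharov and Shen \cite{GS1,GS2} showed that three kinds of geometric symmetries are cluster transformations: the group $\Mod(S)$ of orientation-preserving mapping classes, which may permute the punctures; the group $\Out(G)$ of Dynkin diagram automorphisms; and one copy of $W$ for each puncture. We prove that there are no others.

\begin{thm}[Section~\ref{sec5}]\label{main1}
The natural homomorphism
\[
W^P\rtimes\big(\Mod(S)\times\Out(G)\big)\longrightarrow \mathcal G_{G,S}
\]
is an isomorphism. If $(G',S')$ is a second pair satisfying our assumptions and defining the same mutation class, then $G'\cong G$ and $S'$ is homeomorphic to $S$.
\end{thm}

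In particular, the mapping class group has finite index in $\mathcal G_{G,S}$, and $\mathcal G_{G,S}$ is finitely presented.

For $G=\SL_2$ the corresponding result is known \cite{ASS,BS,BQ}. It rests on the description of all seeds by tagged triangulations \cite{FST}. Cluster modular groups have also been computed for acyclic quivers \cite{ASS} and for further classes of finite mutation type \cite{KG}. Fraser \cite{Fr} computed them for $\Gr(3,9)$ and $\Gr(4,8)$ and conjectured the answer for all Grassmannians. In rank at least two there is no known description of the seeds of $\mathscr A_{G,S}$, and to our knowledge no case of Theorem~\ref{main1} was previously known.

We do not treat the thrice-punctured sphere or surfaces with one or two punctures. Nor do we treat surfaces with marked boundary, where braid groups also act.

\subsection{Cluster variables and polygons}

Let $\conf_n(\mathcal A)$ be the space of configurations of $n$ decorated flags. An ideal $n$-gon in the universal cover of $S$ gives a map $\mathscr A_{G,S}\to\conf_n(\mathcal A)$, which records the decorations at its vertices. Every cluster variable of $\mathscr A_{G,S}$ has a weight at each puncture. We call it \emph{dominant} if all these weights are dominant. Every $W^P$-orbit of cluster variables contains a dominant one.

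\begin{thm}[Section~\ref{towers}]\label{main2}
Every dominant cluster variable of $\mathscr A_{G,S}$ is the pull-back of a cluster variable of $\conf_n(\mathcal A)$ along an ideal $n$-gon in the universal cover of $S$, for some $n$.
\end{thm}

For $G=\SL_k$, the cluster variables of $\conf_{2m}(\mathcal A)$ agree with those of the Grassmannian $\Gr(k,mk)$ up to frozen factors \cite{Fr}. Thus the Grassmannians account for all cluster variables on $S$. Fomin and Pylyavskyy \cite{FP} conjectured that cluster variables on surfaces are invariants of tree-shaped tensor diagrams. Fraser and Pylyavskyy \cite{FrP} extended this picture to punctures, and studied the weights and the Weyl group action there. Theorem~\ref{main2} establishes one part of their picture in every Lie type: a dominant cluster variable depends only on finitely many flags in the universal cover.

We prove Theorem~\ref{main2} by lifting a cluster variable through a tower of double covers. The variable does not grow while the surface does, so it eventually fits into a polygon. This strategy is modeled on the use of coverings and trees for quiver representations \cite{Ri,We}. We work with double covers because one can always mutate along the orbits of an involution. Such mutations need not descend to mutations on $S$. We control the discrepancy by comparing scattering diagrams \cite{GHKK,KS}, using the Donaldson--Thomas transformation computed in \cite{GS1,GS2}. Folding of scattering diagrams was studied earlier by Zhou \cite{Zh}.

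To deduce Theorem~\ref{main1}, we show that the root systems at the punctures are intrinsic to the cluster structure. Theorem~\ref{main2} then recognizes the variables attached to arcs by their weights, and these recover the surface.

\section{Main definitions}

\subsection{Configurations of decorated flags}

Let $U\subset G$ be a maximal unipotent subgroup and let $H$ be a maximal torus normalizing it. Write $\alpha_i$, $\alpha_i^\vee$, $\omega_i$ for the simple roots, simple coroots and fundamental weights. Set $\lambda^*=-w_0\lambda$ and $\omega_i^*=\omega_{i^*}$.

A \emph{decorated flag} is a point of $\mathcal A=G/U$, and $\conf_n(\mathcal A)=G\backslash\mathcal A^n$. The right action of $H$ grades $\mathcal O(\mathcal A)$ by dominant weights. Hence a homogeneous $G$-invariant regular function on $\mathcal A^n$ has a dominant weight at each flag. It does not depend on the flags at which its weight is zero. For $n=2$, the invariants of weight $(\lambda,\mu)$ vanish unless $\mu=\lambda^*$, in which case they form a line. The standard generator $\Delta_i$ of weight $(\omega_i,\omega_i^*)$ pairs the vectors that the two flags determine in two dual fundamental representations.

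A vertex of a triangle and a reduced word for $w_0$ define a seed on $\conf_3(\mathcal A)$ \cite{BFZ,FG1,Le,GS2}. Its $3r$ frozen variables are the functions $\Delta_i$ on the three sides. Its $\ell(w_0)-r\geq1$ mutable variables are called \emph{face variables}. All these seeds are related by mutations. We use three of their properties.
\begin{itemize}
\item[(T1)] The face vertices span a connected subquiver, and every frozen vertex is adjacent to a face vertex.
\item[(T2)] Every face variable spans the space of invariants of its weight.
\item[(T3)] The $2$-form of the seed changes sign when two of the three flags are interchanged.
\end{itemize}
Both assertions of (T1) are invariant under mutation. The first can be read off from the quiver of a bipartite reduced word, and the second from a word in which the relevant letter occurs twice. For (T2), place two of the flags in standard opposite position. An invariant of given weight is then determined by a vector in one weight space of the representation attached to the third flag. For a face variable, which becomes a generalized minor, this weight is extremal. Property (T3) is the dihedral sign-invariance proved in \cite{GS2}.

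Gluing triangles gives the cluster structure on $\conf_n(\mathcal A)$. Its cluster variables are homogeneous, and are regular wherever cyclically adjacent flags are in general position \cite{SW2,IOS}. They are in fact regular on all of $\mathcal A^n$. To see this, attach a new triangle to each side and choose the new flags generically.

\subsection{Moduli spaces of local systems}

The space $\mathscr A_{G,S}$ parametrizes twisted $G$-local systems on $S$ with an invariant decorated flag at each puncture. The space $\mathscr X_{G,S}$ parametrizes local systems for the adjoint group with an invariant flag, called a \emph{framing}, at each puncture \cite{FG1}. The torus $H^P$ acts on $\mathscr A_{G,S}$ by rescaling the decorations. We write $\wt(u)=(\wt_p(u))_{p\in P}$ for the weight of a homogeneous function $u$.

Fix a complete hyperbolic metric of finite area on $S$. An \emph{arc} is a geodesic running from a puncture to a puncture; it may cross itself. Evaluating $\Delta_i$ on the decorations at the ends of an oriented arc $e$ gives a function $\Delta_{e,i}$. Reversing $e$ replaces $i$ by $i^*$, so every arc carries $r$ such functions.

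By a \emph{triangulation} we mean an ideal triangulation $T$ without self-folded triangles, together with a vertex and a reduced word for each triangle. It defines a seed $\bs_T$ with no frozen vertices. Its cluster consists of the \emph{edge variables} $\Delta_{e,i}$ for $e\in T$ and the face variables of the triangles. It has $|\chi(S)|\dim G$ elements. Its exchange matrix and its $2$-form are the sums of those of the triangles. By (T1), its quiver is connected.

The following theorem is proved in \cite{FG1,GS1} for $G=\SL_k$ and in \cite{GS2} in general; see also \cite{Le,IIO}.

\begin{thm}\label{GS}
\begin{enumerate}
\item The seeds $\bs_T$ are related by mutations. They make $(\mathscr A_{G,S},\mathscr X_{G,S})$ a cluster ensemble, whose ensemble map replaces decorations by framings.
\item The group $W^P\rtimes(\Mod(S)\times\Out(G))$ acts by cluster transformations. On $\mathscr X_{G,S}$, the group $W^P$ permutes the framings of a generic local system. On $\mathscr A_{G,S}$, the simple reflection $s_i$ at $p$ multiplies a homogeneous function $u$ by $\mathcal W_{p,i}^{\langle\wt_p(u),\alpha_i^\vee\rangle}$. Here $\mathcal W_{p,i}$ is a function of weight $-\alpha_i$ at $p$ and of weight $0$ elsewhere.
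\item The Donaldson--Thomas transformation is the composite of $*\in\Out(G)$ with the action of $w_0$ at every puncture.
\end{enumerate}
\end{thm}

Part (2) implies that $\wt(wu)=w\wt(u)$ for $w\in W^P$.

\begin{defn}
A \emph{standard seed} is a seed $w\bs_T$, where $w\in W^P$ and $T$ is a triangulation.
\end{defn}

The involution $*$ changes only the reduced words of $T$. So by part (3), if $\bs_T$ is the initial seed, the negative orthant is the $g$-vector cone of a standard seed.

\begin{rmk}\label{triang}
There is a triangulation in which every edge has two distinct ends. For genus $g$ and three punctures, glue the opposite sides of a $(4g+2)$-gon and join its center to its corners. Add further punctures by subdividing a triangle into three. The punctures of a triangulation can be relabeled arbitrarily by a mapping class.
\end{rmk}

\section{Cluster nature of the coroots}

In this section we recover the root systems at the punctures from the cluster structure.

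\subsection{Gradings}

Let $\mathfrak h$ be the rational span of the coroots of $G$. By a \emph{coroot} in $\mathfrak h^P$ we mean a coroot of $G$ placed at a single puncture. For $c\in\mathfrak h^P$ set
\[
\deg_c(u)=\sum_{p\in P}\langle\wt_p(u),c_p\rangle .
\]
For an arc $e$ from $p$ to $q$ we have
\begin{equation}\label{edgedeg}
\deg_c(\Delta_{e,i})=\langle\omega_i,c_p\rangle+\langle\omega_{i^*},c_q\rangle .
\end{equation}
If $c$ is a coroot, then $\deg_c$ is \emph{primitive}: its values on cluster variables generate $\mathbb Z$. This follows from \eqref{edgedeg} for simple coroots, and from the action of $W^P$ in general.

\begin{lem}\label{signs}
Suppose that $c\in\mathfrak h^P$ is not a multiple of a coroot. Then some standard seed contains two variables with $\deg_c>0$ and two variables with $\deg_c<0$.
\end{lem}

\begin{proof}
We are free to replace $c$ by a $W^P$-translate and to choose a triangulation.

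Suppose first that $c$ is supported at one puncture $p$. The hyperplane $c_p^\perp$ is not a wall, so it contains a regular weight. After applying $W$, this weight is strictly dominant. Therefore $\langle\omega_i,c_p\rangle>0>\langle\omega_j,c_p\rangle$ for some $i$ and $j$. Now apply \eqref{edgedeg} to two edges joining $p$ to other punctures.

Suppose next that the support of $c$ has at least two elements. We claim that some triangulation has edges $e_+$ and $e_-$ such that each has an end in the support and they have no common end in the support.
\begin{itemize}
\item If $c_o=0$ for some puncture $o$, take two sides of a triangle whose vertices are $o$ and two punctures in the support.
\item If $|P|\geq4$, the last subdivision in Remark~\ref{triang} gives two edges with four distinct ends.
\item If $P=\{o,p,q\}$, the genus is positive. Start from a triangulation of the surface with the single vertex $o$. Subdivide one triangle by $p$, and then a triangle at $p$ by $q$. Take a loop at $o$ and the edge $pq$.
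\end{itemize}
Make $c$ dominant at the ends of $e_+$ and antidominant at the ends of $e_-$. Since $G$ is simple, a nonzero dominant coweight pairs positively with every $\omega_i$. So the $r\geq2$ variables on $e_+$ have positive degree, and those on $e_-$ have negative degree.
\end{proof}

\begin{lem}\label{gradings}
The map $c\mapsto\deg_c$ is an isomorphism from $\mathfrak h^P$ onto the space of gradings of the cluster structure.
\end{lem}

\begin{proof}
It is injective by Lemma~\ref{signs} and the primitivity of the coroots. The dimension of the space of gradings is the corank of the exchange matrix. This is the dimension of a general fiber of the ensemble map, which is at most $r|P|$ by Theorem~\ref{GS}(1).
\end{proof}

\subsection{Reflections}

Let $\beta\in\mathfrak h^P$ be a coroot. By Theorem~\ref{GS}(2), the reflection $s_\beta\in W^P$ is a nontrivial element of $\mathcal G_{G,S}$ that fixes every homogeneous function with $\deg_\beta=0$.

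\begin{lem}\label{twins}
Let $c\in\mathfrak h^P$, and let $s\in\mathcal G_{G,S}$ be a nontrivial element that fixes every cluster monomial with $\deg_c=0$. Suppose that $\deg_c$ takes both signs on a cluster. Then exactly two variables of this cluster have nonzero degree. The element $s$ interchanges them and fixes the others.
\end{lem}

\begin{proof}
There is a monomial of degree zero that involves every variable of the cluster. It is fixed by $s$, and a cluster monomial determines its factors. Hence $s$ permutes the cluster, and does so nontrivially. This permutation fixes the nonnegative exponent vectors of degree zero, which span the hyperplane $\{\deg_c=0\}$. A nontrivial permutation of coordinates that fixes a hyperplane pointwise is a transposition $(kl)$, and the hyperplane is $\{m_k=m_l\}$.
\end{proof}

\begin{prop}\label{roots}
Let $\phi$ be a cluster isomorphism from $(G,S)$ to $(G',S')$. The induced linear isomorphism $\mathfrak h^P\to\mathfrak h'^{P'}$ maps the set of coroots onto the set of coroots.
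\end{prop}

\begin{proof}
The linear isomorphism exists by Lemma~\ref{gradings}. Let $c$ be the image of a coroot $\beta$. Apply Lemma~\ref{twins} to $c$ and $\phi s_\beta\phi^{-1}$. It shows that no cluster contains two variables of each sign. By Lemma~\ref{signs}, $c$ is a multiple of a coroot. Since $\deg_c$ is primitive, $c$ is a coroot. The same argument applies to $\phi^{-1}$.
\end{proof}

\section{Cluster variables and coverings}

Fix a triangulation $T$ and take $\bs_T$ as the initial seed, with vertex set $K$ and exchange matrix $B$. We use the notation of Appendix~\ref{app}. The weights of the initial variables define a linear map $\wt$ on $\mathbb R^K$. It sends the $g$-vector of a cluster monomial to its weight, and it is surjective by Lemma~\ref{gradings}. We regard each $\deg_c$ as a linear form on $\mathbb R^K$.

\subsection{Double covers}

Let $\pi\colon\widetilde S\to S$ be a connected double cover with deck involution $\iota$. A puncture may have one or two preimages. The surface $\widetilde S$ again satisfies our assumptions. We equip it with the triangulation $\pi^{-1}(T)$ and mark all its data with a tilde.

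The involution $\iota$ acts freely on $\widetilde K$, with quotient $K$. Let $\pi_*\colon\mathbb R^{\widetilde K}\to\mathbb R^K$ add the two coordinates in each fiber, and let $\pi^*\colon\mathbb R^K\to\mathbb R^{\widetilde K}$ duplicate each coordinate. Exchange matrices are sums over triangles, so
\[
\pi_*\widetilde B=B\pi_*,\qquad \langle n,\pi^*\theta\rangle=\langle\pi_*n,\theta\rangle .
\]
Pulling back local systems along $\pi$ gives a restriction map on functions. In the initial coordinates it is
\[
\res(x^my^n)=x^{\pi_*m}y^{\pi_*n}.
\]
The weight of $\res(u)$ at $p$ is the sum of the weights of $u$ at the preimages of $p$.

From \eqref{derivation} we get
\[
\res\circ(\partial_n+\partial_{\iota n})=\partial_{\pi_*n}\circ\res .
\]
Hence $\res$ induces a homomorphism from the $\iota$-invariant part of $\widetilde{\mathbb E}$ to $\mathbb E$. The element $\widetilde\bg$ is $\iota$-invariant; let $\bh\in\mathbb E$ be its image. By uniqueness of the factorization \eqref{factor}, the three factors of $\widetilde\bg$ at $\pi^*\theta$ are $\iota$-invariant, and their images are $\bh^\theta_-$, $\bh^\theta_0$ and $\bh^\theta_+$.

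\begin{prop}\label{central}
We have $\bh=\bg\bz$, where $\bz=\exp\big(\sum_na_n\partial_n\big)$ is central. If $a_n\neq0$, then $\langle n,\cdot\rangle$ is a positive multiple of $\deg_\beta$ for a positive coroot $\beta$.
\end{prop}

\begin{proof}
Every standard seed $w\bs_{T'}$ lifts to a standard seed on $\widetilde S$: pull back $T'$, and use the component $w_p$ at each preimage of $p$. The Poisson coordinates of a triangulation are computed from the framings in its triangles and quadrilaterals, and changing a framing commutes with pull-back. So the Poisson coordinates of the lifted seed restrict to those of $w\bs_{T'}$. Comparing leading terms, $\pi_*$ sends its $c$-vectors to those of $w\bs_{T'}$. By \eqref{duality},
\begin{equation}\label{interior}
\parbox{0.85\textwidth}{if $\theta$ is interior to the cone of a standard seed, then $\pi^*\theta$ is interior to the cone of its lift.}
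\end{equation}

Apply this to the standard seed whose cone is the negative orthant. For $\theta$ in its interior we have $\bg_-^\theta=\bg$ and $\widetilde\bg_-^{\pi^*\theta}=\widetilde\bg$. By Theorem~\ref{scatter}(1), the compatibility of Poisson coordinates says that $\bh$ and $\bg$ agree on all monomials in $y$. Therefore $\bz=\bg^{-1}\bh$ fixes every $y_k$. By \eqref{derivation}, its logarithm involves only those $\partial_n$ with $Bn=0$. These are central.

Let $a_n\neq0$. By Lemma~\ref{gradings}, $\langle n,\cdot\rangle=\deg_c$ for some $c\in\mathfrak h^P$. Let $\theta$ be interior to the cone of a standard seed. Then $\bg_0^\theta=1$, and $\bh_0^\theta=1$ by \eqref{interior}. So $\bz_0^\theta=1$, which gives $\langle n,\theta\rangle\neq0$. Thus $\deg_c$ does not take both signs on any standard seed. By Lemma~\ref{signs}, $c$ is a multiple of a positive coroot. The multiple is positive because $n\geq0$ and the initial variables are dominant.
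\end{proof}

Call a seed on $\widetilde S$ \emph{symmetric} if it is obtained from the initial seed by mutations along $\iota$-orbits. These mutations are always defined. Indeed, in an $\iota$-invariant exchange matrix the entries $b_{k,\iota k}$ and $b_{\iota k,k}$ are equal and have opposite signs. They therefore vanish, the mutations at $k$ and $\iota k$ commute, and the result is again $\iota$-invariant.

The \emph{folded cone} of a symmetric seed with cone $\widetilde C$ is $\{\theta\mid\pi^*\theta\in\widetilde C\}$. It is simplicial, and it is generated by the vectors $\pi_*\widetilde m$, where $\widetilde m$ runs through the $g$-vectors of the seed.

By Proposition~\ref{central}, there are only finitely many hyperplanes $n^\perp$ with $a_n\neq0$. They cut each cluster cone of $S$ into finitely many closed cones of full dimension, which we call \emph{cells}.

\begin{lem}\label{cells}
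Every cell is a folded cone.
\end{lem}

\begin{proof}
We first show that cells and folded cones share the following property: $\bh_0^\theta=1$ at interior points, and $\bh_0^\theta\neq1$ at general points of each facet.

For a folded cone, the first part follows from Theorem~\ref{scatter}(1). A facet is obtained by omitting an orbit $\{k,\iota k\}$ of non-adjacent vertices. By Theorem~\ref{scatter}(2), $\bh_0^\theta$ is there the image of a product $\Psi_n\Psi_{\iota n}$. This image is $\Psi_{\pi_*n}\neq1$.

For a cell we use $\bh_0^\theta=\bg_0^\theta\bz_0^\theta$. Both factors are trivial in the interior. On a facet that runs through the interior of a cluster cone, $\bg_0^\theta=1$ and $\bz_0^\theta\neq1$. On a facet of a cluster cone, $\bg_0^\theta=\Psi_n$, where $\pm n$ is a $c$-vector. The quiver has no isolated vertex, so $Bn\neq0$ by \eqref{duality}. Hence $\bz_0^\theta$ cannot cancel $\Psi_n$.

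Two cones with this property coincide as soon as their interiors meet, since no facet of either one can enter the interior of the other. The positive orthant is both a cell and a folded cone. Suppose that a cell is a folded cone, and consider the adjacent cell across one of its facets. Mutation along the corresponding orbit gives a folded cone on the other side of this facet. Its interior meets that of the adjacent cell, so the two are equal. Every cell is reached from the positive orthant by crossing finitely many facets.
\end{proof}

\begin{rmk}
The group $\SL_2$ illustrates why cells are needed. A cluster may contain the plain and the notched version of an arc ending at a puncture $p$. If $p$ has one preimage, the root hyperplane at $p$ cuts this cone into two cells. They correspond to the two symmetric triangulations of a punctured digon upstairs, one with two plain radii and one with two notched radii.
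\end{rmk}

\subsection{Lifting cluster variables}

\begin{prop}\label{lift}
Let $X$ be a compatible set of dominant cluster variables on $S$. There is a symmetric seed on $\widetilde S$ with the following property. For every $u\in X$, with $g$-vector $m$ and $F$-polynomial $F$, it contains a dominant cluster variable $\widetilde u$ whose $g$-vector and $F$-polynomial satisfy
\[
\pi_*\widetilde m=m,\qquad \res(\widetilde F)=F .
\]
In particular $\res(\widetilde u)=u$ and $\widetilde m+\iota\widetilde m=\pi^*m$.
\end{prop}

\begin{proof}
We first find a cluster containing $X$ whose cone $C$ has an interior point $\theta$ of strictly dominant weight. Let $\lambda$ be the sum of the weights of the elements of $X$. Its stabilizer in $W^P$ is generated by simple reflections. These fix every element of $X$, because all the summands of $\lambda$ are dominant. Take any cluster containing $X$, and a general interior point of its cone near the sum of the $g$-vectors of $X$. The weight of this point is regular and close to $\lambda$. So an element of the stabilizer of $\lambda$ makes it strictly dominant. Apply this element to the cluster.

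The cell containing $\theta$ contains all points of $C$ of dominant weight. By Lemma~\ref{cells}, it is the folded cone of a symmetric seed. Let $u\in X$. Its $g$-vector $m$ spans an extremal ray of $C$, and hence of the cell. Thus $m=t\,\pi_*\widetilde m$ for some $t>0$, where $\widetilde m$ is the $g$-vector of a variable $\widetilde u$ of the symmetric seed. The vector $\pi^*m=t(\widetilde m+\iota\widetilde m)$ is integral, and $\widetilde m,\iota\widetilde m$ belong to a lattice basis. So $t$ is an integer, and $t=1$ because $m$ is primitive.

The weight of $\theta$ is strictly dominant, so $\bz_-^\theta=1$ by Proposition~\ref{central}. Theorem~\ref{scatter}(1) now gives
\[
\res\big(x^{\widetilde m}\widetilde F(y)\big)=\bh_-^\theta(x^m)=\bg_-^\theta(x^m)=x^mF(y).
\]

It remains to show that $\widetilde u$ is dominant. Over a puncture $p$ with one preimage, its weight is $\wt_p(u)$. Suppose that $p$ has two preimages. Let $\beta'$ and $\beta''$ be the copies of a simple coroot at these two punctures, and assume that $\deg_{\beta'}(\widetilde u)<0$. Since $u$ is dominant, $\deg_{\beta''}(\widetilde u)>0$.

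The form $\deg_{\beta'}$ is positive at $\pi^*\theta$, so it takes both signs on the symmetric cluster. By symmetry, so does $\deg_{\beta''}$. By Lemma~\ref{twins}, the reflections $s_{\beta'}$ and $s_{\beta''}$ act on this cluster as transpositions, and both move $\widetilde u$. They commute, so they are equal. This is impossible, since they act differently on weights.
\end{proof}

\subsection{Towers of covers}\label{towers}

\begin{prop}\label{tower}
Let $X$ be a compatible set of dominant cluster variables on $S$. There are an integer $L$, a finite Galois cover $\widehat S\to S$ and a compatible set $\widehat X$ of cluster variables on $\widehat S$ such that:
\begin{enumerate}
\item the dual graph of the lifted triangulation $\widehat T$ has no cycle of length at most $2L$;
\item the set $\widehat X$ is stable under deck transformations, and restriction maps it onto $X$;
\item every element of $\widehat X$ is a cluster variable of a polygon formed by at most $L$ triangles of $\widehat T$.
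\end{enumerate}
\end{prop}

\begin{proof}
Given a tower of double covers of $S$, apply Proposition~\ref{lift} at each step, keeping both $\widetilde u$ and $\iota\widetilde u$. This gives a compatible set $\widehat X$ at the top of the tower, which restricts onto $X$.

The vectors $\widetilde m$ and $\iota\widetilde m$ lie in a common orthant, so $\widetilde m$ and $m$ have the same $\ell^1$-norm. The polynomial $\widetilde F$ has nonnegative coefficients, so it has the same degree and the same sum of coefficients as $F$. The number of neighbors of a vertex in the quiver of a triangulation is bounded in terms of $G$. Consequently there is a number $L_0$, independent of the tower, such that the Laurent expansion of each element of $\widehat X$ involves at most $L_0$ initial variables. Put $L=2L_0$.

The free group $\pi_1(S)$ is residually a finite $2$-group. So it has a normal subgroup of $2$-power index that avoids the finitely many nontrivial conjugacy classes represented by closed paths of length at most $2L$ in the dual graph of $T$. The corresponding cover $\widehat S$ satisfies (1), and it is a tower of double covers.

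The $g$-vectors of the lifts of $u\in X$ add up to the pull-back of the $g$-vector of $u$. Hence the product of these lifts is a cluster monomial invariant under deck transformations. The set of its factors is then invariant too. This proves (2).

Let $\widehat u\in\widehat X$. If it is an initial variable, (3) is clear. Otherwise, let $J$ be the set of vertices whose variables occur in its denominator, so that $|J|\leq L_0$. By Theorem~\ref{CL}, $\widehat u$ is obtained from the initial seed by mutations in $J$. Mutations in different components of the subquiver on $J$ do not affect each other, so we may replace $J$ by one component.

The triangles that contain a vertex of $J$ form a connected subgraph of the dual graph, with at most $L$ vertices. By (1) the induced subgraph is a tree. So these triangles form a polygon whose sides are distinct arcs. Every vertex of $J$ is mutable in this polygon and has the same arrows there as on $\widehat S$. The same mutations therefore produce $\widehat u$ as a cluster variable of the polygon.
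\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Apply Proposition~\ref{tower} to a single variable, and lift the polygon to the universal cover.
\end{proof}

\subsection{Cluster variables attached to arcs}

\begin{lem}\label{cross}
Suppose that two triangles of a triangulation form a quadrilateral with four distinct sides. Let $e$ be their common edge and let $e'$ be the other diagonal. Then $\Delta_{e,i}$ and $\Delta_{e',j}$ are not compatible, for any $i$ and $j$.
\end{lem}

\begin{proof}
Suppose that they are. Flipping $e$ shows that $\Delta_{e',j}$ is also compatible with all variables of the triangulation outside the interior of the quadrilateral. By Theorem~\ref{CL}, it is obtained by mutations at interior vertices of the quadrilateral other than $(e,i)$. We may therefore work on $\conf_4(\mathcal A)$, with $e=13$ and $e'=24$.

Identify $H$ with the common stabilizer of the flags underlying $A_1$ and $A_3$. Let $t\in H$ act by
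\[
(A_1,A_2,A_3,A_4)\longmapsto(A_1,tA_2,A_3,A_4).
\]
On the triangle $134$ this action is trivial. On the triangle $123$ it amounts to rescaling the decorations $A_1$ and $A_3$. So it multiplies every initial variable by a character, and it fixes the monomials $\hat y_k$ at the face vertices.

The $r-1$ characters attached to $\hat y_{(e,l)}$ with $l\neq i$ are trivial on a subtorus $H_0$ of positive dimension. The exchange relations that we used are homogeneous for $H_0$. Hence, for some character $\chi$ of $H_0$,
\[
\Delta_j(tA_2,A_4)=\chi(t)\,\Delta_j(A_2,A_4)\qquad\text{for all }t\in H_0\text{ and all }A_2,A_4 .
\]
This says that $H_0$ acts by scalars on a fundamental representation, which is impossible since $G$ is simple.
\end{proof}

\begin{prop}\label{arcs}
Let $X$ be a compatible set of cluster variables. Suppose that each of them has fundamental weights at two distinct punctures and weight zero elsewhere. Then the elements of $X$ can be written in the form $\Delta_{e,i}$, where the arcs $e$ are simple and no two of them cross.
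\end{prop}

\begin{proof}
Apply Proposition~\ref{tower}, and choose a lift $\widehat u\in\widehat X$ of each $u\in X$. It is a regular function of the flags at the vertices of a polygon. Its weights at these vertices are dominant, and they add up, puncture by puncture, to the weights of $u$. A fundamental weight is not a sum of two nonzero dominant weights. So $\widehat u$ depends on exactly two flags, and has a fundamental weight at each.

It follows that $\widehat u$ is proportional to $\Delta_{\widehat e,i}$ for a diagonal or side $\widehat e$ of the polygon. Both are cluster variables, so they are equal. Therefore $u=\Delta_{e,i}$, where $e$ is the image of $\widehat e$ in $S$.

Suppose that two of these arcs cross, or that one crosses itself. After a deck transformation, we obtain two elements of $\widehat X$ whose arcs cross. Their polygons then meet. By Proposition~\ref{tower}(1), the union of the two is again a polygon with distinct sides. Retriangulate it so that the two arcs are the diagonals of a quadrilateral formed by two triangles. Lemma~\ref{cross} then contradicts the compatibility of $\widehat X$.
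\end{proof}

\section{The cluster modular group}\label{sec5}

We prove a statement about isomorphisms, from which Theorem~\ref{main1} will follow.

\begin{thm}\label{iso}
Let $\phi$ be a cluster isomorphism from $(G,S)$ to $(G',S')$. After composition with an element of $W^P$, it is induced by an isomorphism of Dynkin diagrams and an orientation-preserving homeomorphism $S\to S'$.
\end{thm}

\begin{proof}
By Proposition~\ref{roots}, $\phi$ induces an isomorphism of root systems. It matches their irreducible components, so we may identify $G'$ with $G$ and $P'$ with $P$. The seeds have the same size, so $\chi(S')=\chi(S)$. After composing with an element of $W^P$, we may assume that $\phi$ preserves the simple coroots. It then acts on the weights at each puncture $p$ by a diagram automorphism $\sigma_p$.

Choose a triangulation $T$ of $S$ in which every edge has two distinct ends. Let $X$ be the image under $\phi$ of its set of edge variables. Proposition~\ref{arcs} applies to $X$.

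If $e$ joins $p$ to $q$, then $\phi(\Delta_{e,i})$ has weights $\omega_{\sigma_p(i)}$ and $\omega_{\sigma_q(i^*)}$. It is attached to an arc, so $\sigma_q(i^*)=\sigma_p(i)^*$. Diagram automorphisms commute with $*$, and hence $\sigma_p=\sigma_q$. After composing with an element of $\Out(G)$, we may assume that $\phi$ preserves all weights.

The set $X$ has $3r|\chi(S)|$ elements, and every arc carries $r$ variables. A family of simple arcs on $S'$ without crossings has at most $3|\chi(S)|$ members, with equality only for an ideal triangulation. So $X$ is the set of all edge variables of an ideal triangulation $T'$. Its edges have distinct ends, so each of its triangles has three distinct vertices.

By Theorem~\ref{CL}, the seed $\phi(\bs_T)$ is obtained from $\bs_{T'}$ by mutations at face vertices. By (T1), the components of the subquiver on the face vertices correspond to the triangles. The edge vertices adjacent to a component are exactly those on the sides of its triangle. Thus $\phi$ gives a bijection $t\mapsto t'$ between the triangles of $T$ and those of $T'$. It sends the edge variables of $t$ to those of $t'$, and the face variables of $t$ to cluster variables of $t'$.

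Since weights are preserved, $t$ and $t'$ have the same three punctures as vertices. Moreover $\phi(\Delta_{e,i})=\Delta_{e',i}$, where $e'$ is the side of $t'$ with the same ends as the side $e$ of $t$. The edge $e'$ is determined by $\phi(\Delta_{e,i})$, so it is the same for both triangles adjacent to $e$. The maps $t\to t'$ that preserve the vertices therefore glue to a homeomorphism $f\colon S\to S'$.

Let $u$ be a face variable of $t$. Then $\phi(u)$ is a regular function of the three flags of $t'$, with the same weight as $u$. By (T2) it is a scalar multiple of the same invariant, with the flags matched by $f$. If $f$ reversed the orientation, then by (T3) the isomorphism $\phi$ would send the $2$-form $\Omega$ of $S$ to $-\Omega'$. But a cluster isomorphism sends $\Omega$ to a positive multiple of $\Omega'$, and $\Omega'\neq0$. So $f$ preserves the orientation.

Now $f$ induces a cluster isomorphism that agrees with $\phi$ on $\bs_T$ up to scalars. Proportional cluster variables are equal, so the two isomorphisms coincide.
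\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Theorem~\ref{iso} gives the surjectivity and the last assertion. An element of the kernel acts trivially on $\mathfrak h^P$ by Lemma~\ref{gradings}. It is therefore a mapping class that fixes every puncture. It acts trivially on the Teichm\"uller space of $S$, which embeds in the positive part of $\mathscr X_{G,S}$ through the principal $\operatorname{PGL}_2$ \cite{FG1}. A mapping class with these two properties is trivial when $|P|\geq3$.
\end{proof}

\appendix

\section{Generalities on cluster ensembles and scattering diagrams}\label{app}

\textbf{Seeds.}
A seed consists of a cluster $(x_k)_{k\in K}$ and an integer matrix $B=(b_{kl})$ such that $d_kb_{kl}=-d_lb_{lk}$ for some positive integers $d_k$. It also carries Poisson coordinates $y_k$ on $\mathscr X$. The ensemble map and the $2$-form are
\[
y_l\longmapsto\hat y_l=\prod_kx_k^{b_{kl}},\qquad
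\Omega=\sum_{k,l}d_kb_{kl}\,\mathrm d\log x_k\wedge\mathrm d\log x_l .
\]
Both are compatible with mutations \cite{FG2}. A \emph{cluster isomorphism} is an isomorphism of function fields that sends a seed to a seed with the same exchange matrix. The cluster modular group is the group of cluster automorphisms.

Set $\langle n,m\rangle=\sum_kd_kn_km_k$. A \emph{grading} is an assignment of rational degrees to the $x_k$ for which every $\hat y_l$ has degree zero. Every cluster variable is then homogeneous. The gradings are given by $\deg(x^m)=\langle n,m\rangle$ with $Bn=0$.

\smallskip
\textbf{Compatibility.}
A set of cluster variables is \emph{compatible} if it lies in one cluster. Cluster monomials are linearly independent \cite{GHKK}. In particular, a cluster monomial determines its factors, and proportional cluster variables are equal.

\begin{thm}[Cao--Li \cite{CL}]\label{CL}
\begin{enumerate}
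\item A cluster variable is compatible with every initial variable that does not occur in its denominator.
\item A set of pairwise compatible cluster variables is compatible.
\item A seed that contains the initial variables $x_k$ for all $k\notin J$ is obtained from the initial seed by mutations in $J$.
\end{enumerate}
\end{thm}

\textbf{Cluster cones.}
The remaining results are proved in \cite{GHKK}; see \cite{Na} for an account in a similar notation. Every cluster monomial has the form $x^mF(\hat y)$ and is determined by its \emph{$g$-vector} $m\in\mathbb Z^K$. Its \emph{$F$-polynomial} $F(y)$ has nonnegative integer coefficients and constant term $1$.

The $g$-vectors $m^{(k)}$ of a seed form a basis of $\mathbb Z^K$ and lie in a common orthant. They generate the \emph{cluster cone} of the seed. These cones form a fan in $\mathbb R^K$, in which a mutation crosses a facet. The initial cone is the positive orthant. A cluster Donaldson--Thomas transformation sends the initial seed to a seed whose cone is the negative orthant.

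The Poisson coordinates of a seed have the form $y^{n^{(k)}}(1+\text{higher terms in }y)$. Each \emph{$c$-vector} $n^{(k)}$ is nonnegative or nonpositive. If $(b'_{kl})$ is the exchange matrix of this seed, then
\begin{equation}\label{duality}
\langle n^{(k)},m^{(l)}\rangle=d_k\delta_{kl},\qquad Bn^{(k)}=\sum_lb'_{lk}m^{(l)} .
\end{equation}

\smallskip
\textbf{Wall-crossing.}
For nonzero $n\in\mathbb Z_{\geq0}^K$, define a derivation of $\mathbb Q[x^{\pm1}][[y]]$ by
\begin{equation}\label{derivation}
\partial_n(x^my^{n'})=\langle n,m+Bn'\rangle\,x^my^{n+n'} .
\end{equation}
Then $[\partial_n,\partial_{n'}]=\langle n,Bn'\rangle\partial_{n+n'}$. Let $\mathbb E$ be the pro-unipotent group of automorphisms $\exp(\sum_na_n\partial_n)$. For each $\theta\in\mathbb R^K$, every $\mathbf e\in\mathbb E$ factors uniquely as
\begin{equation}\label{factor}
\mathbf e=\mathbf e_-^\theta\,\mathbf e_0^\theta\,\mathbf e_+^\theta ,
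\end{equation}
where the logarithms of the three factors involve only those $\partial_n$ for which $\langle n,\theta\rangle$ is negative, zero and positive respectively \cite{KS}.

Let $\bg\in\mathbb E$ be the path-ordered product of the cluster scattering diagram from the negative orthant to the positive orthant. It is determined by $B$ and $(d_k)$, so it is invariant under their symmetries.

\begin{thm}[\cite{GHKK}]\label{scatter}
\begin{enumerate}
\item Let $\theta$ be an interior point of the cone of a seed. Then $\bg_0^\theta=1$. For each cluster monomial of this seed, $\bg_-^\theta(x^m)=x^mF(y)$. The Poisson coordinates of this seed are $\bg_-^\theta\big(y^{n^{(k)}}\big)$.
\item Let $\theta$ lie in the relative interior of the face of a cluster cone obtained by omitting some pairwise non-adjacent vertices. Then $\bg_0^\theta$ is the product, over the omitted vertices $k$, of the commuting elements
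\[
\Psi_n=\exp\Big(\frac1{d_k}\sum_{j\geq1}\frac{(-1)^j}{j^2}\,\partial_{jn}\Big),\qquad n=\pm n^{(k)}\geq0 .
\]
\end{enumerate}
\end{thm}

\end{document}
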